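\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\FY}{\mathfrak{Y}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\SA}{\mathscr{A}}
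\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\cms}{/\!\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\CH}{CH}

\title[BPS algebras and coherent $\CD$-modules]{BPS algebras and Grothendieck rings of coherent $\CD$-modules on quiver stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary finite quiver $Q$ we consider all coherent $\CD$-modules, holonomic or not, on the stack of representations of $Q$. Parabolic induction makes their rational Grothendieck group into an algebra. We prove that a Riemann--Roch map sends this algebra isomorphically onto the BPS algebra inside the preprojective cohomological Hall algebra, and that it carries the filtration by Gelfand--Kirillov dimension to the filtration by cohomological degree. This extends Lusztig's categorification of half of a Kac--Moody enveloping algebra to the whole BPS algebra.

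It follows that the number of isomorphism classes of representations of $Q$ over $\mathbf{F}_q$ is the Hilbert polynomial of the Gelfand--Kirillov filtration. Dividing by the induced classes gives the cuspidal polynomials of Bozec and Schiffmann. For totally negative quivers the Grothendieck ring is freely generated by the intersection cohomology of quiver varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A quiver $Q$ has two Hall algebras. The older one consists of functions on the set of isomorphism classes of representations of $Q$ over a finite field $\mathbf{F}_q$. The newer one is the cohomological Hall algebra (CoHA), built from the Borel--Moore homology of the stack of modules over the preprojective algebra $\Pi_Q$. A perverse filtration cuts out a subalgebra of the CoHA, the \emph{BPS algebra}, which is the enveloping algebra of the BPS Lie algebra \cite{Dav25}. After extension of scalars, this Lie algebra is the positive half of the Maulik--Okounkov Lie algebra \cite{BD,SV}.

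Davison, Hennecart and Schlegel Mejia proved that the BPS algebra of a totally negative quiver is freely generated by the intersection cohomology of the coarse moduli spaces of $\Pi_Q$-modules \cite{DHS22}. They later found generators and relations for every quiver \cite{DHS23}. As a result, the two Hall algebras match numerically. The Poincar\'e polynomial of the BPS algebra gives the dimension of the Hall algebra over $\mathbf{F}_q$, and that of its generators gives the cuspidal polynomials of \cite{BS}.

These equalities are obtained by comparing generating series. They leave open which objects on the stack of representations of $Q$ are responsible for the BPS classes. The answer given in this paper is: \emph{the coherent $\CD$-modules, and all of them}.

\subsubsection{Holonomic modules and degree zero}
Lusztig realised half of a Kac--Moody enveloping algebra by perverse sheaves on quiver stacks \cite{Lus}. Hennecart showed that characteristic cycles map this realisation multiplicatively to the degree zero part of a seminilpotent CoHA \cite{Hen}. Lan has studied a $K$-theoretic version for mixed Hodge modules \cite{Lan}. The modules in these works are holonomic. Their characteristic cycles are Lagrangian, so they see only cohomological degree zero, which accounts for the constant terms of the counting polynomials. The other coefficients call for larger singular supports.

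\subsubsection{Coherent sheaves and their quantisations}
P\u{a}durariu and Toda recover BPS cohomology from the topological $K$-theory of quasi-BPS categories \cite{PT23}. They also propose certain categories of coherent sheaves on cotangent stacks as classical limits of categories of $\CD$-modules \cite{PT25}. Our theorem fits this proposal, but concerns the $\CD$-modules themselves and their algebraic Grothendieck group.

On smooth symplectic varieties, the Grothendieck group of a quantisation is governed by the cell decomposition of Bellamy, Dodd, McGerty and Nevins \cite{BDMN}, and Baranovsky and Ginzburg have found restrictions on the Chern characters of quantisable sheaves \cite{BG}. The stack of $\Pi_Q$-modules is singular and has infinite-dimensional homology. We determine exactly which of its classes can be quantised.

\subsection{The main results}

\subsubsection{The Hall algebra of coherent $\CD$-modules}
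Let $Q$ be any finite quiver, with loops and multiple arrows allowed. For a dimension vector $\dd$, let $\FM_\dd=V_\dd/G_\dd$ be the stack of representations. Let $\CC_\dd$ be the Abelian category of coherent $\CD$-modules on $\FM_\dd$, that is, of finitely generated strongly $G_\dd$-equivariant modules over the Weyl algebra $\CD(V_\dd)$. Put
\[
\sG_Q=\bigoplus_\dd \sG_\dd,\qquad \sG_\dd=K_0(\CC_\dd)\otimes\Q .
\]
Pulling back to the stack of short exact sequences and pushing forward to the middle term defines a product on $\sG_Q$. Let $F_k\sG_\dd$ be the span of the classes of modules of Gelfand--Kirillov dimension at most $\dim V_\dd+k$. Thus $F_0$ is spanned by the holonomic modules.

\subsubsection{The Riemann--Roch isomorphism}
The cotangent stack $T^*\FM_\dd$ is the stack of $\dd$-dimensional $\Pi_Q$-modules. A good filtration on $M\in\CC_\dd$ gives a coherent sheaf $\gr M$ on it. We define the \emph{Mukai vector}
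\[
\nu(M)=\td(T_{\FM_\dd})^{-1}\cap\tau(\gr M),
\]
where $\tau$ is the Riemann--Roch transformation to Borel--Moore homology. A priori $\nu(M)$ is an infinite sum in the completed CoHA. We grade the CoHA so that Lagrangian cycles have degree zero, and write $\BPS_Q=\bigoplus_\dd\BPS_\dd$ for the BPS algebra.

\begin{theorem}[see \S\ref{sec:proof}]\label{thm:main}
Let $Q$ be a finite quiver.
\begin{enumerate}
\item The Mukai vector of every coherent $\CD$-module lies in the BPS algebra, and
\[
\nu\colon\sG_Q\longrightarrow\BPS_Q
\]
is an isomorphism of algebras.
\item For all $\dd$ and $k$ we have $\nu(F_k\sG_\dd)=\bigoplus_{j\geq-2k}\BPS^{j}_\dd$.
\item The image of $\bigoplus_\dd K_0(\CC_\dd)$ is a $\Z$-form of $\BPS_Q$, free of finite rank in each dimension vector.
\end{enumerate}
\end{theorem}

Part (1) describes the BPS algebra without reference to a perverse filtration or to vanishing cycles. It also shows that $\sG_\dd$ is finite-dimensional, even for wild $Q$.

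\subsubsection{Counting representations by Gelfand--Kirillov dimension}
The \emph{Hilbert polynomial} of a finite-dimensional filtered vector space is $\sum_k\dim(F_k/F_{k-1})\,q^k$.

\begin{corollary}[see \S\ref{sec:counting}]\label{cor:count}
The Hilbert polynomial of $\sG_\dd$ is the number of isomorphism classes of $\dd$-dimensional representations of $Q$ over $\mathbf{F}_q$. For $\dd\neq0$, the Hilbert polynomial of the quotient of $\sG_\dd$ by the classes induced from smaller dimension vectors is the absolutely cuspidal polynomial $C^{\mathrm{abs}}_{Q,\dd}(q)$ of Bozec and Schiffmann.
\end{corollary}

\subsubsection{Freeness for totally negative quivers}
Recall that $Q$ is \emph{totally negative} if each vertex has at least two loops and any two vertices are adjacent. Let $\CM_\dd$ be the coarse moduli space of $\Pi_Q$-modules, and let $\Sigma$ be the set of dimension vectors of simple $\Pi_Q$-modules.

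\begin{corollary}[see \S\ref{sec:counting}]\label{cor:free}
If $Q$ is totally negative, then $\sG_Q$ is the free associative algebra on $\bigoplus_{\dd\in\Sigma}\mathrm{IH}^*(\CM_\dd)$. If instead $Q$ has no loops, then the class of every holonomic module, regular or not and with any singular support, lies in the subalgebra generated by the constant modules on the stacks $\FM_{1_i}$, $i\in Q_0$.
\end{corollary}

\subsubsection{Method and scope}
The map $\nu$ commutes with smooth pullback and projective pushforward. We may therefore add a complete flag at each vertex, a device familiar from \cite{HLRV}. The cotangent stack of the flagged stack has a Harder--Narasimhan stratification whose pieces are built from smooth Nakajima varieties. This gives one upper bound for the Grothendieck group and another for the perverse piece, and the two bounds are the same number. Modules induced from tautological bundles show that both are attained.

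Our treatment of the unstable strata adapts the microlocal Morse theory of McGerty and Nevins \cite{MN14b,MN16}. The deformation in \S\ref{sec:taut} goes back to Crawley-Boevey and Van den Bergh \cite{CBV}. The formula for $\nu$ is that of the microlocal Euler class in \cite{BNT}. Tautological generation of BPS cohomology was recently proved in \cite{DHKSV,DH}; we do not use these results, but see Remark~\ref{rem:lie}.

The theorem is limited to quivers. We prove nothing for Higgs bundles or other $2$-Calabi--Yau categories, and we do not determine the torsion in $K_0(\CC_\dd)$. The known structure and character of the BPS algebra are used in the two corollaries, but not in the proof of Theorem~\ref{thm:main}.

\subsection{Conventions and notations}
\begin{itemize}
\item Varieties are defined over $\C$, and (co)homology has rational coefficients.
\item Cotangent stacks are taken with their classical structure.
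\item For smooth $f$, the functor $f^*$ is the exact pullback of left $\CD$-modules. We write $f_+$ for the derived direct image. See \cite{DG} for these functors on stacks.
\item The class of a bounded complex is the alternating sum of the classes of its cohomology objects.
\item A filtered complex gives a spectral sequence from the cohomology of its associated graded to the associated graded of its cohomology. Our filtrations are exhaustive and bounded below, so these spectral sequences converge.
\end{itemize}

\section{Coherent $\CD$-modules on quotient stacks}\label{sec:D}

Let $\FY=Y/G$, where $Y$ is a smooth quasi-projective variety and $G$ is a connected linear algebraic group. We write $\CC(\FY)$ for the category of coherent strongly equivariant $\CD_Y$-modules, and $\sG(\FY)=K_0(\CC(\FY))\otimes\Q$. Every $M\in\CC(\FY)$ has a $G$-stable good filtration. The sheaf $\gr M$ lives on $T^*\FY=\mu^{-1}(0)/G$, where $\mu$ is the moment map, and its class does not depend on the filtration.

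A morphism $f\colon\FY\to\FY'$ gives the correspondence
\[
T^*\FY\xleftarrow{\ f_d\ }\FY\times_{\FY'}T^*\FY'\xrightarrow{\ f_\pi\ }T^*\FY' .
\]
The \emph{projective} morphisms that we use are composites of closed immersions and representable smooth projective morphisms.

\subsection{Excess}
The singular support $\SSu(M)\subset T^*Y$ is coisotropic. We call $\delta(M)=\dim\SSu(M)-\dim Y$ the \emph{excess} of $M$. It does not depend on the presentation of $\FY$. When $Y$ is a vector space, it is the Gelfand--Kirillov dimension of $M$ minus $\dim Y$. Let $F_k\sG(\FY)$ be the span of the modules of excess at most $k$.

\begin{lemma}\label{lem:excess}
\begin{enumerate}
\item Smooth pullback and projective pushforward preserve $F_k$.
\item Let $\Omega\subset T^*Y$ be open, and suppose that $\dim(\SSu(M)\cap\Omega)\leq\dim Y+k$. Then $M$ has a submodule $M'$ of excess at most $k$ with $\SSu(M/M')\cap\Omega=\varnothing$.
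\end{enumerate}
\end{lemma}

\begin{proof}
(1) The case of pullback is clear. For pushforward we work on atlases. A coisotropic subvariety has excess at most $k$ exactly when $\omega^{k+1}$ vanishes on its smooth locus, where $\omega$ is the symplectic form. In that case $\omega^{k+1}$ also vanishes on the smooth locus of each of its subvarieties. Now $\SSu(f_+M)\subset f_\pi f_d^{-1}\SSu(M)$, and the two symplectic forms have the same pullback to the correspondence. By generic smoothness, $\omega^{k+1}$ vanishes on each component of $\SSu(f_+M)$.

(2) Let $M'$ be the largest submodule of excess at most $k$. By the purity theorem of Gabber and Kashiwara \cite[\S2.4]{Kas}, every component of $\SSu(M/M')$ has dimension greater than $\dim Y+k$. No such component can meet $\Omega$.
\end{proof}

\subsection{The Mukai vector}
Put $\sH^j(\FY)=\HO^{\BM}_{2\dim\FY-j}(T^*\FY)$.

If $f$ is smooth, then $f_\pi$ is smooth and $f_d$ is a closed immersion, and we put $f^\sharp=f_{d*}f_\pi^*$. If $f$ is a closed immersion, then $f_d$ is an affine bundle. If $f$ is smooth, projective and representable, then $f_d$ is the inclusion of the zero locus of a section of $T_f^\vee$. In these two cases there is a pullback $f_d^!$, and we put $f_\sharp=f_{\pi*}f_d^!$. We extend this to composites. Both $f^\sharp$ and $f_\sharp$ preserve the degree $j$.

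Let $\tau$ be the Riemann--Roch transformation of \cite{EG}, followed by the cycle class map. It is normalised so that $\tau(\CO)=\td(T)\cap[-]$ on a smooth stack with tangent complex $T$. Define
\[
\nu\colon\sG(\FY)\to\prod_j\sH^j(\FY),\qquad\nu(M)=\td(T_\FY)^{-1}\cap\tau(\gr M).
\]
This class is supported on $\SSu(M)/G$. Hence
\begin{equation}\label{eq:bound}
\nu(F_k\sG(\FY))\subset\prod_{j\geq-2k}\sH^j(\FY).
\end{equation}

\begin{proposition}\label{prop:RR}
We have $\nu f^*=f^\sharp\nu$ for $f$ smooth, and $\nu f_+=f_\sharp\nu$ for $f$ projective.
\end{proposition}

\begin{proof}
Filtering the pullback and the relative de Rham complex in the usual way \cite{Lau} gives
\begin{equation}\label{eq:laumon}
[\gr f^*M]=f_{d*}f_\pi^*[\gr M],\qquad[\gr f_+M]=f_{\pi*}\bigl(\omega_f\otimes f_d^*[\gr M]\bigr).
\end{equation}
Here $f_d^*$ is the flat pullback for a closed immersion, and the Koszul complex of the defining section for a smooth projective morphism. The map $\tau$ commutes with proper representable pushforward. It commutes with these pullbacks up to the Todd class of the virtual tangent bundle, which is $T_f$ for $f_\pi$ and $-T_f^\vee$ for $f_d$.

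The first claim now follows from $\td(T_\FY)=\td(T_f)\,f^*\td(T_{\FY'})$. The second follows from the same identity together with $\td(-T_f^\vee)\ch(\omega_f)=\td(T_f)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:retract}
Let $G$ be reductive with Borel subgroup $B$ and Weyl group $W$, and let $f\colon Y/B\to Y/G$ be the projection. Then $f_+f^*$ on $\sG(Y/G)$ and $f_\sharp f^\sharp$ on $\sH(Y/G)$ are both multiplication by $(-1)^{\dim G/B}|W|$.
\end{lemma}

\begin{proof}
The cohomology modules of $f_+f^*M$ are $M\otimes\HO^{i+\dim G/B}(G/B)$. For the second claim, $f_d^!f_{d*}$ is the cap product with the Euler class of $T_f^\vee$, which we integrate over the fibres $G/B$.
\end{proof}

\section{Hall algebras and BPS algebras}

\subsection{Induction}\label{sec:ind}
Let $V$ be a representation of a connected reductive group $G$, and let $\beta$ be a cocharacter of $G$. Subscripts such as $0$, $+$, $-$ and $\geq0$ refer to the weights of $\beta$. Let $L\subset P$ be the subgroups with Lie algebras $\g_0\subset\g_{\geq0}$, and consider
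\[
V_0/L\xleftarrow{\ a\ }V_{\geq0}/P\xrightarrow{\ p\ }V/G .
\]
The morphism $a$ is smooth. The morphism $p$ is the composite of the closed immersion into $V/P$ and the bundle $V/P\to V/G$. Put $\Ind=p_+a^*$ and $\ind=p_\sharp a^\sharp$. Proposition~\ref{prop:RR} gives
\begin{equation}\label{eq:hom}
\nu\circ\Ind=\ind\circ\nu .
\end{equation}

We make both operations explicit. Let $X=T^*V$, and let $\pr\colon X_{\geq0}\to X_0$ be the projection. On $X_{\geq0}$ the moment map has two components, $\mu_L\circ\pr$ and $\mu_+\colon X_{\geq0}\to(\g_-)^*$. Let $p'\colon G\times_PX_{\geq0}\to X$ be the action map.

Flat and Gysin pullbacks commute with pushforward along closed immersions. So $\ind$ is the composite of three maps: smooth pullback to $\{\mu_L\circ\pr=0\}/P$, Gysin pullback to the zero locus of $\mu_+$, and pushforward along $p'$. Likewise, the filtrations behind \eqref{eq:laumon} represent $\Ind N$ by a filtered complex with associated graded
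\begin{equation}\label{eq:grind}
Rp'_*\bigl(\mathrm{Kos}(\mu_+)\otimes\pr^*\gr N\otimes\chi\bigr),
\end{equation}
where $\mathrm{Kos}$ denotes the Koszul complex and $\chi$ is a fixed character of $L$.

Take $V=V_\dd$ and a cocharacter with two weights. Then $\Ind$, applied to external products, is the product of $\sG_Q$. The above description of $\ind$ is the product of the CoHA $\bigoplus_\dd\sH(\FM_\dd)$, as given in \cite[Appendix A]{DHS22}. By \eqref{eq:hom}, the map $\nu$ is multiplicative.

\subsection{The BPS algebra}\label{sec:BPS}
Given a morphism $\varpi$ from $T^*\FY$ to a variety, put
\[
\SA(\FY)=\varpi_*\mathbb{D}\Q_{T^*\FY}[-2\dim\FY].
\]
Its hypercohomology is $\sH(\FY)$. Let $\sP(\FY)\subset\sH(\FY)$ be the image of the hypercohomology of ${}^{\mathfrak p}\tau^{\leq0}\SA(\FY)$. This is a graded subspace, and it does not change when $\varpi$ is composed with a finite morphism.

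For $\FY=\FM_\dd$ we take the semisimplification map $T^*\FM_\dd\to\CM_\dd$. Then $\sP(\FM_\dd)=\BPS_\dd$ by definition \cite[\S1.2.2]{DHS22}.

Smooth pullbacks, Gysin pullbacks and proper pushforwards over the base are induced by morphisms of complexes \cite[\S4]{DHS22}. Therefore $\ind$ is induced by a morphism $\SA(V_0/L)\to\SA(V/G)$ of complexes on $X\cms G$. For $f\colon V/B\to V/G$, the maps $f^\sharp$ and $f_\sharp$ are also induced by morphisms of complexes on $X\cms G$. In particular $f^\sharp$ and $f_\sharp$ preserve $\sP$.

\subsection{Some examples}
Let $Q$ be the Kronecker quiver with $m$ arrows, and let $\dd=(1,1)$. Then $\CC_\dd$ consists of the strongly $\Gm$-equivariant modules on $\C^m$. Its Grothendieck group is spanned by the delta module at the origin and by extensions of the modules induced from linear subspaces $\mathbf{P}^k\subset\mathbf{P}^{m-1}$, which have excess $k$. The theorem says that these classes form a basis. The Hilbert polynomial is $2+q+\dots+q^{m-1}$, the number of orbits of $\mathbf{F}_q^*$ on $\mathbf{F}_q^m$.

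For the quiver with one loop, $\CC_n$ is equivalent to the category of finitely generated modules over $\CD(\C^n)\rtimes S_n$ \cite{Gun}. So $\dim\sG_n$ is the number of partitions of $n$. The theorem refines this number to $\sum_{\lambda\vdash n}q^{\ell(\lambda)}$, which counts similarity classes of $n\times n$ matrices over $\mathbf{F}_q$.

\section{The stack of flagged representations}\label{sec:flag}

Fix $\dd\neq0$, and delete the vertices outside its support. Let $B\subset G_\dd$ be a Borel subgroup, and put $\FF=V_\dd/B$.

\subsection{Legs and Harder--Narasimhan strata}
Let $\tilde Q$ have vertex set $I=\{(i,k):i\in Q_0,\ 1\leq k\leq d_i\}$. It contains $Q$, with $i$ identified with $(i,d_i)$, and has additional arrows $x_{i,k}\colon(i,k)\to(i,k+1)$. We call the vertices outside $Q$ \emph{leg vertices}. For $J\subset I$, define a dimension vector by
\[
\ee_J(i,k)=\#\{l\leq k:(i,l)\in J\}.
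\]
If $J\neq\varnothing$, some coordinate of $\ee_J$ equals $1$. Write $\tilde\FM_\ee$ for the stack of representations of $\tilde Q$, and write $\tilde\FM_{\ee_I}=V/G$ and $X=T^*V$. Then $\FF$ is the open substack of $V/G$ on which all $x_{i,k}$ are injective.

Choose $0<\epsilon<1/(2|\ee_I|)$. Let $r_v=\epsilon$ at leg vertices and $r_v=1$ elsewhere. For a generic rational $\theta\in[1,2]^I$, the slope $\theta\cdot\ee/r\cdot\ee$ has two properties on nonzero vectors $\ee\leq\ee_I$:
\begin{itemize}
\item vectors with the same slope are proportional;
\item a vector supported on leg vertices has larger slope than any vector that is not.
\end{itemize}

View $X$ as the representation space of the double of $\tilde Q$, and stratify it by Harder--Narasimhan type \cite{Rei}. Let $U\subset X$ be the open set of representations with no nonzero subrepresentation supported on leg vertices. By the second property, $U$ is a union of strata.

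A type $\gamma$ determines a cocharacter $\beta$, with larger weights on factors of larger slope. We use the notation of \S\ref{sec:ind}. Let $X_0^\sst\subset X_0$ be the locus where all factors are semistable, and let $X^\sst_{\geq0}=\pr^{-1}(X_0^\sst)$. The stratum of type $\gamma$ is
\[
S_\gamma\cong G\times_PX^\sst_{\geq0}.
\]
Order the strata of $U$ by a total order refining the order on Harder--Narasimhan polygons. The union $U_\gamma$ of the strata up to and including $\gamma$ is then open, $S_\gamma$ is closed in it, and $X_{\geq0}\cap U_\gamma=X^\sst_{\geq0}$.

\begin{lemma}\label{lem:legs}
\begin{enumerate}
\item We have $T^*\FF=(U\cap\mu^{-1}(0))/G$.
\item A stratum of $U$ meeting $\mu^{-1}(0)$ has type $(\ee_{J_1},\dots,\ee_{J_s})$ for a set partition $\{J_1,\dots,J_s\}$ of $I$. Each set partition gives exactly one type.
\item Forgetting the legs defines a closed immersion $\mu^{-1}(0)\cms G\to T^*V_\dd\cms G_\dd$.
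\end{enumerate}
\end{lemma}

\begin{proof}
Fix a leg, and let $y_k$ be the arrow opposite to $x_k=x_{i,k}$. At a leg vertex the preprojective relation reads $x_{k-1}y_{k-1}=y_kx_k$.

(1) If all the $x_k$ are injective, every nonzero submodule is nonzero at a vertex of $Q$. Otherwise, take the least $k$ for which $x_k$ has a kernel. The relation shows that $y_{k-1}$ kills this kernel, so the kernel is a submodule.

(2) The first Harder--Narasimhan factor is not supported on leg vertices. By the slope inequalities, no factor has a nonzero submodule supported there. The argument of (1) shows that the dimension vector of each factor is nondecreasing along the legs. The increments of $\ee_I$ all equal $1$, so these vectors are the $\ee_J$ of a set partition. They are pairwise non-proportional, so there is exactly one way to order them by slope.

(3) The invariant functions are generated by traces of cycles \cite{LP}. If a cycle visits a leg vertex, then up to rotation it contains a subpath $x_ky_k$. The relation at $(i,k+1)$ replaces this subpath by $y_{k+1}x_{k+1}$, or, if $k+1=d_i$, by a combination of cycles in the double of $Q$. Repeating this moves the whole cycle into the double of $Q$.
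\end{proof}

By (3), we may define $\sP(\FF)$ using either of the two affine quotients.

A semistable $\Pi_{\tilde Q}$-module of dimension $\ee_J$ is stable. The stack of such modules is $\CN_J\times B\Gm$, where $\CN_J$ is a smooth Nakajima variety, possibly empty. Indeed, a vertex of dimension one serves as a framing \cite{CB}. For a set partition $\gamma$, put $\CN_\gamma=\prod_{J\in\gamma}\CN_J$ and $\FS_\gamma=(S_\gamma\cap\mu^{-1}(0))/G$.

\begin{lemma}\label{lem:strata}
The map $(\pr,\mu_+)\colon X^\sst_{\geq0}\to X_0^\sst\times(\g_-)^*$ is smooth. The map $\FS_\gamma\to\prod_J(\CN_J\times B\Gm)$ is an iterated affine bundle divided by a unipotent group, and $\dim\FS_\gamma-\dim\FF=\frac12\dim\CN_\gamma$.
\end{lemma}

\begin{proof}
Let $z\in X_0^\sst$. The map $\g_-\to X_-$, $\xi\mapsto\xi z$, is injective, because a semistable module has no nonzero map to a semistable module of smaller slope. For $w>0$, the weight $w$ component of $\mu_+$ is an affine function of the component in $X_w$, once the components of lower weight are fixed. Its linear part is the transpose of $\g_{-w}\to X_{-w}$, so it is surjective. This proves the first two claims. For the last, compare
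\begin{align*}
\dim\FS_\gamma&=\textstyle\sum_J(\dim\CN_J-1)+\dim X_+-2\dim\g_+,\\
\dim\FF&=\textstyle\sum_J(\tfrac12\dim\CN_J-1)+\dim X_+-2\dim\g_+.\qedhere
\end{align*}
\end{proof}

\subsection{The geometry of the quiver varieties}\label{sec:nak}
Let $\CN=\CN_\gamma$, of dimension $2m$. Let $\Gm$ act on $\CN$ by scaling the cotangent directions of $T^*V_0$. The symplectic form has weight one. All limits at $0$ exist, because $\CN$ is projective over the affine quotient.

Let $Z_i$ be the components of the fixed locus, and let $C_i$ be their attracting sets. The symplectic form pairs the tangent weights $w$ and $1-w$. Hence $C_i\to Z_i$ is an affine bundle of rank $m$.

\begin{lemma}\label{lem:chow}
The groups $\CH_*(Z_i)$ are finitely generated. The cohomology of $\CN$ is even, and
\[
\textstyle\sum_i\dim\CH_k(Z_i)_\Q=\dim\HO^{2m-2k}(\CN)\qquad\text{for all }k\in\Z .
\]
\end{lemma}

\begin{proof}
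Let $T=\Gm^2$ scale the arrows and the opposite arrows separately. The components of $\CN^T$ are smooth and projective.

On $\CN\times\CN$ the diagonal is the transverse zero locus of a section of a vector bundle, which is the middle cohomology of a three-term complex of tautological bundles \cite[\S7.3]{Nak}. This uses only that a nonzero map between stable modules of equal slope is invertible, so it holds for our stability condition and in the presence of loops. Taking $T$-fixed parts shows that the diagonal of each component of $\CN^T$ is a sum of external products of cycles. By \cite{ES}, the Chow groups of these components are finitely generated and map isomorphically to their homology.

The diagonal subgroup of $T$ filters each $Z_i$ by affine bundles over components of $\CN^T$. So $\CH_*(Z_i)$ is finitely generated, and rationally it equals $\HO^\BM_*(Z_i)$. Finally, the $C_i$ filter $\CN$, and the resulting long exact sequences split by parity. Thus $\bigoplus_i\HO^\BM_{2k}(Z_i)\cong\HO^\BM_{2k+2m}(\CN)=\HO^{2m-2k}(\CN)$.
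\end{proof}

Summing over all set partitions $\gamma$ of $I$, we define
\[
n_k=\sum_\gamma\dim\HO^{\dim\CN_\gamma-2k}(\CN_\gamma),\qquad n=\sum_kn_k .
\]

\subsection{Tautological classes}\label{sec:taut}
Fix a nonempty $J\subset I$. In this subsection only, write $\tilde\FM_{\ee_J}=V/G$, and put $\bar G=G/\Gm$. The moment map takes values in $\bar\g^*$. Its localised Euler class lies in the Borel--Moore homology of $\mu^{-1}(0)/\bar G$. Let $\vir_J\in\sH(\tilde\FM_{\ee_J})$ be the pullback of this class, and put
\[
\sT_J=\HO^*(B\bar G)\cap\vir_J,\qquad\CP_J=\pi_*\Q_{\CN_J}[\dim\CN_J],
\]
where $\pi\colon\CN_J\to\mu^{-1}(0)\cms G$ is the natural projective morphism.

\begin{lemma}\label{lem:taut}
\begin{enumerate}
\item The complex $\CP_J$ is a semisimple perverse sheaf. There is a morphism $\CP_J\to\SA(\tilde\FM_{\ee_J})$ whose image on hypercohomology contains $\sT_J$.
\item The space $\sT_J$ is spanned by Mukai vectors of classes in $\sG(\tilde\FM_{\ee_J})$.
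\item The restriction of $\sT_J$ to the stable locus is $\HO^*(\CN_J)\cap[\CN_J\times B\Gm]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\ee_J$ is indivisible, there is $\lambda\in\Z^I$ with $\lambda\cdot\ee_J=0$ and $\lambda\cdot\ee\neq0$ for all $0<\ee<\ee_J$. Consider the family
\[
\mathfrak{Z}=\{(z,t)\in T^*V\times\mathbf{A}^1:\mu(z)=t\lambda\}/\bar G,
\]
with affinisation $\varpi\colon\mathfrak{Z}\to\mathcal{B}$. Its stable locus $\mathbf{N}$ is smooth over $\mathbf{A}^1$ with central fibre $\CN_J$, and the map $\pi\colon\mathbf{N}\to\mathcal{B}$ is projective. For $t\neq0$ every module is simple, so $\mathfrak{Z}$, $\mathbf{N}$ and $\mathcal{B}$ agree over $t\neq0$.

Nearby cycles commute with proper pushforward. Hence $\CP_J$ is the complex of nearby cycles of the constant perverse sheaf on $\mathcal{B}|_{t\neq0}$, and so it is perverse. It is semisimple by the decomposition theorem.

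Let $i$ and $j$ be the inclusions of $t=0$ and $t\neq0$ in $\mathcal{B}$, and put $K=\varpi_*\mathbb{D}\Q_{\mathfrak{Z}}$. The Gysin map $K\to i_*i^!K[2]$ factors through $j_*j^*K$: one multiplies by the generator of $\HO^1(\Gm)$ and then applies the boundary map. Since $j^*K=j^*\pi_*\mathbb{D}\Q_{\mathbf{N}}$, we obtain a morphism
\[
\pi_*\mathbb{D}\Q_{\mathbf{N}}\longrightarrow j_*j^*K\longrightarrow i_*i^!K[2].
\]
By adjunction and proper base change, this is the same as a morphism
\[
\CP_J\longrightarrow i^!K[-\dim\CN_J].
\]
Let $c\in\HO^*(B\bar G)$. Over $t\neq0$, the class $c\cap[\mathbf{N}]$ agrees with the cap product of $c$ and the localised Euler class of $\mathfrak{Z}$. So our morphism sends $c|_{\CN_J}$ to the cap product of $c$ and the localised Euler class of the central fibre.

Now compose with pullback along $\mu^{-1}(0)/G\to\mu^{-1}(0)/\bar G$, which is smooth of relative dimension $-1$. Since $2\dim\tilde\FM_{\ee_J}=\dim\CN_J-2$, the target of the composite is $\SA(\tilde\FM_{\ee_J})$.

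(2) For a finite-dimensional representation $R$ of $\bar G$, consider the Chevalley--Eilenberg complex
\[
E_R=\CD(V)\otimes^{L}_{\mathbf{U}(\bar\g)}R .
\]
Its cohomology modules are coherent and strongly equivariant. Its associated graded is the tensor product of $R$ with the Koszul complex of $\mu$. Thus $\nu(E_R)=\ch(R)\,u\cap\vir_J$, where $u=\td(V^*)\td(\bar\g^*)^{-1}$ is a unit in the completion of $\HO^*(B\bar G)$.

By (1), $\sT_J$ is finite-dimensional, so all classes of large degree annihilate $\vir_J$. The classes $\ch(R)$ span $\HO^*(B\bar G)$ modulo any given high degree. Hence the $\nu(E_R)$ span $\sT_J$.

(3) On the stable locus $\mu$ is a submersion, so $\vir_J$ restricts to the fundamental class. The map $\HO^*(B\bar G)\to\HO^*(\CN_J)$ is surjective by the theorem of McGerty and Nevins \cite{MN18}.
\end{proof}

\subsection{The perverse piece}

\begin{proposition}\label{prop:P}
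We have $\dim\sP^{-2k}(\FF)\leq n_k$ for all $k$, and $\sP(\FF)$ vanishes in odd degrees. The space $\sP(\FF)\cap\nu(\sG(\FF))$ has dimension at least $n$.
\end{proposition}

\begin{proof}
Let $\CP_\gamma=\oplus_*\bigl(\boxtimes_{J\in\gamma}\CP_J\bigr)$, where $\oplus$ is the direct sum map on coarse moduli spaces. This map is finite \cite[\S2.3]{DHS22}, so $\CP_\gamma$ is a semisimple perverse sheaf. By Lemma~\ref{lem:strata},
\[
\varpi_*\mathbb{D}\Q_{\FS_\gamma}[-2\dim\FF]\cong\CP_\gamma\otimes\HO^*(B\Gm)^{\otimes|\gamma|}.
\]
This complex lies in nonnegative perverse degrees, and its zeroth perverse cohomology is $\CP_\gamma$.

The triangles of the stratification show that $\SA(\FF)$ also lies in nonnegative perverse degrees. They show as well that its zeroth perverse cohomology has a filtration whose graded pieces are subobjects of the $\CP_\gamma$. These subobjects are direct summands. Taking hypercohomology proves the first assertion.

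For each $\gamma$, consider the classes
\begin{equation}\label{eq:products}
\ind\bigl(\boxtimes_{J\in\gamma}t_J\bigr)\big|_{T^*\FF},\qquad t_J\in\sT_J .
\end{equation}
By Lemma~\ref{lem:taut}(1) and \S\ref{sec:BPS}, they come from a morphism $\CP_\gamma\to\SA(\FF)$. So they lie in $\sP(\FF)$. By Lemma~\ref{lem:taut}(2) and \eqref{eq:hom}, they lie in $\nu(\sG(\FF))$.

Over $U_\gamma$, the map $p'$ is the inclusion of $S_\gamma$, and the section $\mu_+$ is transverse to zero. The restriction of \eqref{eq:products} to $(U_\gamma\cap\mu^{-1}(0))/G$ is therefore the pushforward from $\FS_\gamma$ of the smooth pullback of $\boxtimes_Jt_J$. All strata have even homology, so this pushforward is injective. By Lemma~\ref{lem:taut}(3), these restrictions span a space of dimension $\dim\HO^*(\CN_\gamma)$. The classes \eqref{eq:products} vanish on the earlier strata. Taken together for all $\gamma$, they therefore span a space of dimension at least $n$.
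\end{proof}

\section{$\CD$-modules on the stack of flagged representations}\label{sec:span}

We now show that $\dim\sG(\FF)\leq n$. Fix a type $\gamma$. A module on $V/G$ is called \emph{negligible} if its singular support misses $U_\gamma$. A module on $V_0/L$ is called negligible if its singular support misses $X_0^\sst$.

\subsection{The stable locus}

\begin{proposition}\label{prop:stable}
Let $\gamma$ be a set partition. The Grothendieck group of $\CC(V_0/L)$ modulo negligible modules is finitely generated. Rationally, it is spanned by a family of modules which consists, for each $k$, of $\dim\HO^{\dim\CN_\gamma-2k}(\CN_\gamma)$ modules of excess at most $k$.
\end{proposition}

\begin{proof}
We keep the notation of \S\ref{sec:nak}, and use two known results.

The first is the quantum form of Serre's description of coherent sheaves on a Proj. The centre of $L$ contains a torus $\Gm^{|\gamma|}$ acting trivially on $V_0$, and the quotient of $L$ by this torus acts freely on $X_0^\sst$. Hamiltonian reduction of the microlocalisation of $\CD(V_0)$ gives a $\Gm$-equivariant quantisation $\mathcal{W}$ of $\CN$. Reduction identifies $\CC(V_0/L)$ modulo negligible modules with the category of good equivariant $\mathcal{W}$-modules, and it sends singular support to support. See \cite[Proposition 2.8]{KR}, \cite[\S5]{MN14a} and \cite[\S\S5.4--5.5]{BPW}.

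The second is the cell decomposition of \cite[\S\S1.1--1.4]{BDMN}. It applies to any smooth symplectic variety with a $\Gm$-action for which the form has positive weight and all limits exist. Filter the category of good equivariant $\mathcal{W}$-modules by support in closed unions of attracting sets. The theorem says that the subquotient for $C_i$ is equivalent to the category of coherent modules over a sheaf of filtered algebras $\CD_i$ on $Z_i$. The equivalence is local over $Z_i$, and $\gr\CD_i$ is the algebra of functions on the symplectic reduction of $C_i$. In our case the form has weight one, so this reduction involves only the tangent weights $0$ and $1$, and it is $T^*Z_i$.

Since $Z_i$ is smooth, every coherent $\CD_i$-module has a finite resolution by modules induced from vector bundles. So $K_0(Z_i)$ surjects onto the Grothendieck group of $\CD_i$, which is finitely generated by Lemma~\ref{lem:chow}. Rationally, this group is spanned by the modules $\CD_i\otimes_{\CO}\CO_Y$, where $Y$ runs through closed subvarieties whose classes form a basis of $\CH_*(Z_i)_\Q$.

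Let $Y$ have dimension $k$, and lift the corresponding object to $N\in\CC(V_0/L)$. On the open union of attracting sets in which $C_i$ is closed, the reduction of $N$ is supported on the preimage of $Y$ in $C_i$. This preimage has dimension $m+k$. So $\SSu(N)$ has dimension at most $\dim V_0+k$ on the corresponding open subset of $X_0^\sst$. By Lemma~\ref{lem:excess}(2), we may choose the lift $N$ to have excess at most $k$. Lemma~\ref{lem:chow} counts these modules.
\end{proof}

\subsection{The unstable strata}
Let $\CC_\gamma\subset\CC(V/G)$ be the Serre subcategory of modules with $\SSu(M)\cap U_\gamma\subset S_\gamma$.

\begin{proposition}\label{prop:unstable}
For $N\in\CC(V_0/L)$, the cohomology modules of $\Ind N$ lie in $\CC_\gamma$, and they are negligible if $N$ is. The classes $[\Ind N]$ generate $K_0(\CC_\gamma)$ modulo the classes of negligible modules.
\end{proposition}

\begin{proof}
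\emph{Step 1: the symbol of an induced module.}
By Lemma~\ref{lem:strata}, the Koszul complex in \eqref{eq:grind} is a resolution on $X^\sst_{\geq0}$. Over $U_\gamma$, the complex \eqref{eq:grind} is therefore a single equivariant sheaf $\CF_N$ on $S_\gamma$, with
\[
\CF_N|_{X^\sst_{\geq0}}=\bigl(\pr^*\gr N/(\mu_+)\bigr)\otimes\chi .
\]
The spectral sequence degenerates over $U_\gamma$. Hence $\HO^i(\Ind N)$ is negligible for $i\neq0$, and $\HO^0(\Ind N)$ has a good filtration whose associated graded on $U_\gamma$ is $\CF_N$. This proves the first assertion.

\smallskip
\emph{Step 2: restriction.}
Since $a$ is smooth and $p$ is projective, $\Ind$ has a right adjoint $\Res$, which is a shift of $a_+p^!$.

Let $u_1,\dots,u_l\in\CD(V)$ be the linear coordinates on $V_-$ together with the constant vector fields along $V_+$, chosen homogeneous for $\beta$. They commute, they have weights $c_j>0$, and their symbols cut out $X_{\geq0}$. The unipotent radical of $P$ is contractible. So, up to a fixed shift, the complex of $\CD(V_0)$-modules underlying $\Res M$ is the Koszul complex
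\[
K(M)=\Lambda(\varepsilon_1,\dots,\varepsilon_l)\otimes M,\qquad d=\textstyle\sum_j\varepsilon_ju_j .
\]
It is graded by the weights of $\beta$, with $\varepsilon_j$ of weight $-c_j$.

Let $u'_j$ be the conjugate generators, so that $[u_j,u'_k]=\delta_{jk}$. By strong equivariance, $\beta$ acts infinitesimally on $M$ by $-\sum c_ju_j'u_j$ plus a constant. For $h=-\sum c_ju_j'\,\partial/\partial\varepsilon_j$ we compute
\[
dh+hd=-\textstyle\sum_jc_j\bigl(u_j'u_j+\varepsilon_j\,\partial/\partial\varepsilon_j\bigr),
\]
which is the weight operator of $K(M)$ plus a constant. Hence the cohomology of $K(M)$ lies in a single weight $w_0$, independent of $M$.

A good filtration on $M$ gives a filtration on $K(M)$, whose associated graded is
\[
K(\gr M)=R\mathrm{Hom}_X(\CO_{X_{\geq0}},\gr M).
\]
The cohomology of this complex is finitely generated over $\CO(X_{\geq0})$. That ring has nonpositive weights, and its weight zero part is $\CO(X_0)$. So each weight space of the cohomology is finitely generated over $\CO(X_0)$. The spectral sequence in weight $w_0$ shows that $\Res M$ has coherent cohomology, and that this cohomology is negligible if $M$ is.

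\smallskip
\emph{Step 3: restriction detects modules on the stratum.}
Let $M\in\CC_\gamma$ be non-negligible, and put $r=\dim G/P$.

First consider an equivariant coherent sheaf $\CF$ on $S_\gamma=G\times_PX^\sst_{\geq0}$, and let $\mathcal{V}$ be the normal bundle of $S_\gamma$ in $U_\gamma$. Equivariant sheaves on $S_\gamma$ are Tor-independent of the fibre $X^\sst_{\geq0}$, which has codimension $r$. Hence on $X^\sst_{\geq0}$ the complex $K(\CF)$ has no cohomology below degree $r$, and
\[
\HO^{r+j}K(\CF)=\bigl(\CF\otimes\Lambda^j\mathcal{V}\bigr)\big|_{X^\sst_{\geq0}}\otimes\det(\g_-).
\]
View these as graded sheaves on $X_0^\sst$; their weights are bounded above. The restriction of $\mathcal{V}$ is a quotient of $X_-\otimes\CO$, and $X_-$ has negative weights. So the highest weight occurs in $\HO^r$ and in no other degree.

On $U_\gamma$, the sheaf $\gr M$ has a finite filtration by powers of the ideal of $S_\gamma$, with quotients $\CF$ as above. Let $w$ be the highest weight occurring for any of these quotients. Then the weight $w$ part of $K(\gr M)$, restricted to $X_0^\sst$, is nonzero and concentrated in degree $r$. It therefore survives the spectral sequence, and $w=w_0$.

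We conclude that $\HO^iK(M)$ is negligible for $i\neq r$, while $\rho(M)=\HO^rK(M)$ is not. Moreover, on $X_0^\sst$ the sheaf $\gr\rho(M)$ is the highest weight part of $\HO^rK(\gr M)$. In particular, $\rho$ is exact on $\CC_\gamma$ modulo negligible modules, and it kills only negligible modules.

Apply this to the sheaf $\CF_N$ of Step 1. The cocharacter $\beta$ acts trivially on $N$, and the components of $\mu_+$ are functions of negative weight. So the highest weight part of $\pr^*\gr N/(\mu_+)$ is $\gr N$. This gives an isomorphism of coherent sheaves
\begin{equation}\label{eq:resind}
\gr\rho\bigl(\HO^0\Ind N\bigr)\cong\gr N\qquad\text{on }X_0^\sst .
\end{equation}

\smallskip
\emph{Step 4: generation.}
For $M\in\CC_\gamma$, we argue by induction on $e(M)=\dim(\SSu\rho(M)\cap X_0^\sst)$. If this set is empty, then $M$ is negligible by Step 3.

Otherwise, let $C$ be the cone of the counit $\Ind\Res M\to M$. Its cohomology modules lie in $\CC_\gamma$. The functor $\Res$ takes the counit to a split epimorphism, so
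\[
\Res\Ind\Res M\cong\Res M\oplus\Res C[-1].
\]
Modulo negligible modules, $\Res M$ and $\Res\Ind\Res M$ each have a single cohomology module. By \eqref{eq:resind}, these two modules have the same support on $X_0^\sst$, with the same multiplicities along its components. Hence the cohomology of $\Res C$ has singular support of dimension less than $e(M)$ on $X_0^\sst$.

Since $\rho$ is exact, $e(\HO^iC)<e(M)$ for all $i$. The identity $[M]=[\Ind\Res M]+[C]$ completes the induction.
\end{proof}

\begin{corollary}\label{cor:span}
The group $K_0(\CC(\FF))$ is finitely generated. The space $\sG(\FF)$ has a spanning family which consists, for each $k$, of $n_k$ elements of $F_k\sG(\FF)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:legs}(1), $\CC(\FF)$ is the quotient of $\CC(V/G)$ by the modules whose singular support misses $U$. It has a finite filtration whose subquotients are the categories $\CC_\gamma$ modulo negligible modules. By Lemma~\ref{lem:legs}(2), only set partitions contribute.

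The Grothendieck group is right exact for Serre quotients. By Proposition~\ref{prop:unstable}, we therefore obtain generators by inducing the generators of Proposition~\ref{prop:stable}. Induction preserves $F_k$ by Lemma~\ref{lem:excess}(1).
\end{proof}

\section{The Riemann--Roch isomorphism}\label{sec:proof}

We first prove the theorem for flagged representations.

\begin{theorem}\label{thm:flag}
The Mukai vector is an isomorphism $\sG(\FF)\to\sP(\FF)$. It maps $F_k\sG(\FF)$ onto $\bigoplus_{j\geq-2k}\sP^j(\FF)$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:span} and Proposition~\ref{prop:P},
\[
\dim\sG(\FF)\leq n,\qquad\dim\sP(\FF)\leq n,\qquad\dim\bigl(\sP(\FF)\cap\nu(\sG(\FF))\bigr)\geq n .
\]
So $\nu$ is injective with image $\sP(\FF)$, and the spanning family of Corollary~\ref{cor:span} is a basis. In particular,
\[
\dim F_k\sG(\FF)\geq\sum_{l\leq k}n_l\geq\dim\bigoplus_{j\geq-2k}\sP^j(\FF).
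\]
Together with \eqref{eq:bound}, this proves the second claim.
\end{proof}

\subsection{Removing the flags}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $\dd=0$ is trivial. For $\dd\neq0$, let $f\colon\FF\to\FM_\dd$ forget the flags, and let $c\neq0$ be the integer of Lemma~\ref{lem:retract}. We use Proposition~\ref{prop:RR} throughout, as well as the fact that $f^\sharp$ and $f_\sharp$ preserve $\sP$.

Let $x\in\sG_\dd$. Then $c\,\nu(x)=f_\sharp\nu(f^*x)$. This lies in $f_\sharp\sP(\FF)\subset\BPS_\dd$, by Theorem~\ref{thm:flag}.

If $\nu(x)=0$, then $\nu(f^*x)=f^\sharp\nu(x)=0$. Hence $f^*x=0$, and so $cx=f_+f^*x=0$. Thus $\nu$ is injective.

Let $\alpha\in\bigoplus_{j\geq-2k}\BPS^j_\dd$. By Theorem~\ref{thm:flag}, $f^\sharp\alpha=\nu(y)$ for some $y\in F_k\sG(\FF)$. Then $c\alpha=\nu(f_+y)$, and $f_+y\in F_k\sG_\dd$ by Lemma~\ref{lem:excess}(1). This proves surjectivity and, with \eqref{eq:bound}, part (2). Multiplicativity was shown in \S\ref{sec:ind}, so part (1) follows.

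Finally, $f^*$ embeds $K_0(\CC_\dd)$ modulo torsion in $K_0(\CC(\FF))$ modulo torsion. The latter group is finitely generated by Corollary~\ref{cor:span}. The product is defined over $\Z$, so part (3) follows.
\end{proof}

\begin{remark}\label{rem:lie}
The complexes $E_R$ from the proof of Lemma~\ref{lem:taut} can be defined for every quiver and nonzero dimension vector. Their Mukai vectors span the space of tautological classes capped with the reduced virtual class. In view of the tautological generation theorem of Davison and Hennecart \cite{DH}, they single out the BPS Lie algebra inside $\sG_Q$.
\end{remark}

\section{Kac polynomials and cuspidal polynomials}\label{sec:counting}

For a vector space $E$ in even nonpositive degrees, write $h(E)=\sum_k\dim(E^{-2k})\,q^k$. Let $A_{Q,\dd}(q)$ be the Kac polynomial, which counts absolutely indecomposable representations of dimension $\dd$. We use the following known facts. In them, the product in dimension vectors $\dd,\ee$ is multiplied by $(-1)^{\langle\dd,\ee\rangle}$, where $\langle-,-\rangle$ is the Euler form of $Q$.
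\begin{enumerate}
\item[(a)] The algebra $\BPS_Q$ is the enveloping algebra of a Lie algebra $\g^\BPS$ with $h(\g^\BPS_\dd)=A_{Q,\dd}(q)$. If $Q$ has no loops, the degree zero part of $\g^\BPS$ is the positive half of the Kac--Moody algebra of $Q$ \cite{Dav25}.
\item[(b)] Let $\BPS_+=\bigoplus_{\dd\neq0}\BPS_\dd$. Then $h\bigl((\BPS_+/\BPS_+^2)_\dd\bigr)=C^{\mathrm{abs}}_{Q,\dd}(q)$, by \cite{DHS22} for totally negative quivers and by \cite{DHS23} in general.
\item[(c)] For totally negative $Q$, the algebra $\BPS_Q$ is free on $\bigoplus_{\dd\in\Sigma}\mathrm{IH}^*(\CM_\dd)$ \cite{DHS22}.
\end{enumerate}
The sign twist changes neither the subspace generated by given homogeneous elements nor the freeness of the algebra.

\begin{proof}[Proof of Corollary~\ref{cor:count}]
By Theorem~\ref{thm:main}(2), the Hilbert polynomial of $\sG_\dd$ is $h(\BPS_\dd)$. By (a) and the Poincar\'e--Birkhoff--Witt theorem,
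\[
\sum_\dd h(\BPS_\dd)\,z^\dd=\operatorname{Exp}_{q,z}\Bigl(\sum_{\dd\neq0}A_{Q,\dd}(q)\,z^\dd\Bigr).
\]
The right-hand side counts all isomorphism classes of representations over $\mathbf{F}_q$, by the Krull--Schmidt theorem and Galois descent \cite{BS}.

The map $\nu$ sends the span of the induced classes onto the graded subspace $\BPS_+^2$. The second assertion therefore follows from Theorem~\ref{thm:main}(2) and (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
The first assertion follows from Theorem~\ref{thm:main}(1) and (c).

Now let $Q$ have no loops. By Theorem~\ref{thm:main}(2), the span of the holonomic classes is identified with the degree zero part of $\BPS_Q$. By (a), this part is generated in the dimension vectors $1_i$. There the stack is $B\Gm$, and its Grothendieck group is spanned by the constant module.
\end{proof}

\end{document}
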